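\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}

\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\BB}{\mathfrak{B}}
\newcommand{\Free}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pair}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[The Schur property is not a Lipschitz invariant]{The Schur property is not a Lipschitz invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

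\begin{abstract}
We construct a separable Banach space with the Schur property that is Lipschitz isomorphic to its direct sum with $c_0$. Hence the Schur property is not preserved by Lipschitz isomorphisms, and a single Schur space contains a bi-Lipschitz copy of every separable metric space. The Radon-Nikod\'ym property (RNP), which is equivalent to the Schur property among Lipschitz-free spaces, behaves in the opposite way. We show that a metric measure space of finite Hausdorff dimension can be cut, up to a null set, into countably many pieces that embed into RNP spaces if and only if it can be cut into pieces that embed into products of a Euclidean space and a compact purely 1-unrectifiable space.
\end{abstract}

\maketitle

\section{Introduction}

Two properties of Banach spaces meet in the theory of purely 1-unrectifiable metric spaces. A Banach space has the \textit{Schur property} if its weakly null sequences are norm null, and the \textit{Radon-Nikod\'ym property} (RNP) if its Lipschitz curves are almost everywhere differentiable. Neither implies the other \cite{BR,Hagler}. Nevertheless, Aliaga, Gartland, Petitjean and Proch\'azka \cite[Theorem C]{AGPP} proved that they coincide for the Lipschitz-free space $\Free(M)$ over a complete metric space $M$, and that both hold exactly when $M$ is purely 1-unrectifiable. Every such $M$ therefore embeds isometrically into a space having both properties. This article is about the converse question: what does either property of the target say about the geometry of the spaces that embed into it?

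The RNP is defined through Lipschitz curves, so it is preserved by \textit{Lipschitz isomorphisms}, that is, by bi-Lipschitz bijections. Kalton \cite{Kalton} showed that the Schur property is not preserved by uniform homeomorphisms. His examples come from uniformly continuous sections of quotient maps, and this method cannot reach the Lipschitz category: by a theorem of Godefroy and Kalton \cite{GK}, a quotient map onto a separable space that has a Lipschitz section also has a linear one. Our main result settles the Lipschitz case.

\begin{maintheorem}\label{ThmA}
There is a separable Banach space $Z$ with the Schur property that is Lipschitz isomorphic to $Z\oplus c_0$. Moreover, every separable Banach space $Y$ containing $Z$ is Lipschitz isomorphic to $Y\oplus c_0$.
\end{maintheorem}

The closest earlier results are very recent. The first separable Banach spaces that are Lipschitz isomorphic but not isomorphic were found in \cite{O1}; see also Tanaka \cite{Tanaka}. In \cite{O2}, a separable space $Z$ is constructed that is Lipschitz isomorphic to $Z\oplus c_0$ and contains no copy of $c_0$. Theorem \ref{ThmA} replaces the absence of $c_0$ by the much stronger Schur property.

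The general plan of Section \ref{sec:A} should be credited to \cite{O1,O2}. It consists in hiding extra coordinates along slowly moving directions and then lifting the resulting perturbation to a better space. The main new ingredient is the factorization theorem of Section \ref{sec:factor}, which lets the better space be a Schur space. Its gliding hump arguments descend from \cite[Lemma 4.5]{Kalton} and from the compact reduction of \cite{ANPP}. Our proof does not use any result of \cite{O1,O2}.

\medskip
\noindent\textbf{Embeddings into Schur spaces.}
It follows that, for separable spaces, the Schur property of the target puts no restriction on bi-Lipschitz geometry.

\begin{maintheorem}\label{ThmB}
There is a separable $\mathcal{L}_\infty$-space with the Schur property into which every separable metric space bi-Lipschitz embeds, with distortion bounded by a universal constant.
\end{maintheorem}

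Isometric embeddings cannot be expected here, since a Banach space that contains an isometric copy of the metric space $\ell_2$ contains a linear copy of it \cite{GK}. Theorems \ref{ThmA} and \ref{ThmB} are proved in Section \ref{sec:A}.

\medskip
\noindent\textbf{Embeddings into RNP spaces.}
For RNP targets there are real obstructions. Those of Cheeger and Kleiner \cite{CK} and of Ostrovskii \cite{Ostrovskii} come from differentiation along large families of curves, and \cite[Theorem D]{AGPP} says that no obstruction exists when curve fragments are absent. We show that, in finite dimension and up to null sets, differentiation along curve fragments is the only obstruction, and that products with Euclidean spaces account for all the remaining examples. A subset $K$ of a Banach space \textit{has tangents} if every Lipschitz map from a compact subset of $\RR$ into $K$ is differentiable almost everywhere.

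\begin{maintheorem}\label{ThmC}
Let $M$ be a complete separable metric space of finite Hausdorff dimension and let $\mu$ be a finite Borel measure on $M$. The following are equivalent.
\begin{enumerate}[label={\upshape(\roman*)}]
\item Almost all of $M$ is covered by countably many sets that bi-Lipschitz embed into Banach spaces with the RNP.
\item Almost all of $M$ is covered by countably many compact sets that are bi-Lipschitz equivalent to sets having tangents.
\item Almost all of $M$ is covered by countably many compact sets, each of which bi-Lipschitz embeds into some $\RR^n\times P$, where $n\le\dim_H M$ and $P$ is compact and purely 1-unrectifiable.
\end{enumerate}
\end{maintheorem}

David and Eriksson-Bique \cite{DE} proved an infinitesimal splitting for Euclidean embeddings of spaces with thick curve families. Caama\~no, Eriksson-Bique and Soultanis \cite{CES} proved that Lipschitz differentiability spaces inside RNP spaces are countably rectifiable. Theorem \ref{ThmC} assumes no differentiable structure and gives a bi-Lipschitz splitting. It concerns only almost all of $M$: we do not characterize the spaces that embed into an RNP space in one piece. The proof is in Section \ref{sec:rnp}.

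\medskip
\noindent\textbf{Notation.}
Banach spaces are real. We write $B_r(p)$ for a closed ball, $[F]_r=\{x: d(x,F)\le r\}$, and $\lambda$ for Lebesgue measure on $\RR$. The Lipschitz constant of $g$ is $\Lip(g)$. A set of real Lipschitz functions is \textit{bounded} if $\|g\|_\infty+\Lip(g)$ is bounded on it. The symbols $\vee$ and $\wedge$ denote maximum and minimum, and
$$\theta(t)=0\vee\big(1\wedge(2-|t|)\big),\qquad \varphi(t)=0\vee(1-|t|).$$

\subsection{Preliminaries on Schur spaces}\label{pre:schur}
In an $\ell_1$-sum of Banach spaces, a weakly null sequence whose components all tend to $0$ in norm is norm null. Otherwise a subsequence would be a small perturbation of a disjointly supported one, and hence equivalent to the basis of $\ell_1$. In particular, $\ell_1$-sums of Schur spaces are Schur spaces.

We also use three classical theorems (see \cite{BL} for the first).
\begin{itemize}
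\item (Sobczyk) A bounded operator from a subspace of a separable space into $c_0$ extends to the whole space.
\item (Aharoni \cite{Aharoni}) Every separable metric space bi-Lipschitz embeds into $c_0$, with universally bounded distortion.
\item (Bourgain and Pisier \cite{BP}) Every separable Banach space $Z$ is contained in a separable $\mathcal{L}_\infty$-space $Y$ such that $Y/Z$ has the Schur property. If $Z$ has the Schur property, then so does $Y$.
\end{itemize}

\subsection{Preliminaries on curve fragments}
A \textit{fragment} in $K$ is a Lipschitz map $\gamma:A\to K$ with $A\subset\RR$ compact. The space $K$ is \textit{purely 1-unrectifiable} if no fragment with $\lambda(A)>0$ is bi-Lipschitz. Following \cite[Section 5]{AGPP}, we set
$$d_{ur}(x,y)=\inf\lambda\big([\min A,\max A]\setminus A\big),$$
the infimum being over 1-Lipschitz fragments $\gamma:A\to K$ with $\gamma(\min A)=x$ and $\gamma(\max A)=y$. This is a pseudometric, and $d_{ur}\le d$. If $f$ is a Lipschitz map from $K$ into a Banach space and $(f\circ\gamma)'=0$ almost everywhere, then interpolating linearly across the gaps of $A$ gives
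\begin{equation}\label{eq:gaps}
\|f(\gamma(t))-f(\gamma(s))\|\le\Lip(f\circ\gamma)\,\lambda([s,t]\setminus A)\qquad(s\le t\text{ in }A).
\end{equation}

One deep result is needed, and only for Theorem \ref{ThmC}. By De Philippis and Rindler \cite{DR}, the decomposability bundle of a singular measure is a proper subspace almost everywhere. Together with Alberti and Marchese \cite[Lemma 7.5]{AM}, this gives the following statement.

\begin{theorem}\label{thm:cone}
Let $\nu\neq0$ be a finite Borel measure on $\RR^m$ that is singular with respect to Lebesgue measure, and let $\eps>0$. There are a unit vector $a$ and a compact set $F$ with $\nu(F)>0$ such that every Lipschitz $\sigma:\RR\to\RR^m$ satisfies $|a\cdot\sigma'|\le\eps|\sigma'|$ almost everywhere on $\sigma^{-1}(F)$.
\end{theorem}

\section{Factorization through Schur spaces}\label{sec:factor}

Throughout this section, $M$ is a bounded, complete, separable metric space with base point $0$.

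\begin{definition}
A sequence $(g_n)$ of functions on $M$ is \textit{escaping} if there is $\delta>0$ such that, for every finite $F\subset M$, the function $g_n$ vanishes on $[F]_\delta$ for all large $n$. It is \textit{concentrating} if, for every finite $F\subset M$ and every $\delta>0$,
$$\limsup_{n\to\infty}\ \diam\big(\{g_n\neq0\}\cap[F]_\delta\big)\le2\delta ,$$
where $\diam\emptyset=0$. A bounded set of Lipschitz functions is \textit{thin} if each sequence in it has a subsequence that is constant, escaping or concentrating.
\end{definition}

\begin{theorem}\label{thm:factor}
Let $q:M\to c_0$ be a Lipschitz map with $q(0)=0$ whose coordinate functions form a thin set. Then there are a separable Schur space $Z$, a map $K:M\to Z$ with $K(0)=0$ and $\Lip(K)\le2\Lip(q)$, and a linear operator $Q:Z\to c_0$ with $\|Q\|\le1$, such that $q=Q\circ K$.
\end{theorem}

The proof takes up the rest of the section. We enlarge the set $\B_0$ of coordinates of $q$ to a countable family of bounded sets, so that the functions produced by a gliding hump argument inside one member always belong to another member. No uniform bound on the members is needed, because they enter the norm of $Z$ with small weights.

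\subsection{Cutoff functions and the family $\BB$}
Fix a dense sequence $(x_j)$ in $M$. Put $F_N=\{x_1,\dots,x_N\}$ and $d_N=d(\cdot,F_N)$. In this section $\delta$ is always a power of $2$, and $r_k=16^{-k}$. For $N,j,k\ge1$ define
$$\beta_{N,\delta}=\theta(d_N/\delta),\qquad \psi_{j,k}=\theta\Big(\frac{d(\cdot,x_j)}{4r_k}\Big)\,(1-\beta_{j-1,r_k}),$$
with $\beta_{0,\delta}=0$. We call these countably many functions \textit{cutoffs}. Each $\psi_{j,k}$ is $(2/r_k)$-Lipschitz. The second factor, which removes the neighborhoods of the earlier points, is borrowed from the proof of Aharoni's theorem.

For $p\in M$, let $\psi^p_k=\psi_{j,k}$, where $j$ is the least index with $d(p,x_j)\le3r_k$. Then
\begin{equation}\label{eq:psi}
\psi^p_k=1\text{ on }B_{r_k}(p),\qquad \psi^p_k=0\text{ outside }B_{11r_k}(p).
\end{equation}

From a bounded set $\B$ of Lipschitz functions we form the following sets.
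\begin{enumerate}[(a)]
\item $\chi\B=\{\chi g:g\in\B\}$, where $\chi$ is a fixed cutoff.
\item $P_k\B=\{\psi_{j,k}\,g: j\ge1,\ g\in\B\}$.
\item $S_\delta\B$, the set of all sums
$$\sum_{i\ge1}\beta_{N_{i+1},\delta/4}\,(1-\beta_{N_i,\delta})\,g_i\qquad(1\le N_1<N_2<\cdots,\ g_i\in\B).$$
\item $A\B$, the set of all sums
$$\sum_{k\ge L}(\psi^p_k-\psi^p_{k+1})\,(g_k-g_k(p))\qquad(p\in M,\ L\ge1,\ g_k\in\B).$$
\end{enumerate}

All these sets are bounded. This is clear for (a) and (b). In (c), the terms form a bounded set and the $i$th term vanishes outside $\{d_{N_i}>\delta\}\cap\{d_{N_{i+1}}<\delta/2\}$. These sets are pairwise disjoint. In (d), the $k$th term vanishes outside $B_{11r_k}(p)\setminus B_{r_{k+1}}(p)$, and each point lies in at most two such annuli. On the $k$th annulus $|g_k-g_k(p)|\le11r_k\Lip(g_k)$, so the Lipschitz constant of the $k$th term is at most a universal multiple of $\Lip(g_k)$.

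Let $\BB$ be the smallest family of sets that contains $\B_0$ and $\{1\}$ and is closed under (a)--(d). It is countable.

For a finitely supported signed measure $\mu$ on $M$, write $|\mu|_\B=\sup_{g\in\B}|\pair{\mu,g}|$. A sequence $(\mu_n)$ of such measures is \textit{null} if $\pair{\mu_n,g}\to0$ for every $g\in\bigcup\BB$. Let $\mathcal{R}$ be the unital algebra generated by the cutoffs. By (a), if $(\mu_n)$ is null and $\chi\in\mathcal{R}$, then $(\chi\mu_n)$ is null.

\subsection{Two gliding hump lemmas}

\begin{lemma}[No Escape]\label{lem:escape}
If $(\mu_n)$ is null and $\B\in\BB$, then for every $\delta$,
$$\lim_{N\to\infty}\ \limsup_{n\to\infty}\ |\mu_n|_{(1-\beta_{N,\delta})\B}=0 .$$
\end{lemma}

\begin{proof}
Suppose that the upper limit exceeds some $\eps>0$ for infinitely many $N$, and let $N_1$ be one of them. Assume that such an $N_i$ has been chosen, along with functions $u_1,\dots,u_{i-1}$, each of the form $\chi g$ with $\chi\in\mathcal{R}$ and $g\in\B$. Choose $n_i>n_{i-1}$ and $g_i\in\B$ with
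$$|\pair{\mu_{n_i},(1-\beta_{N_i,\delta})g_i}|>\eps,\qquad |\pair{\mu_{n_i},u_1+\dots+u_{i-1}}|<\eps/2 .$$
Then choose another such index $N_{i+1}>N_i$, so large that $d_{N_{i+1}}\le\delta/4$ on $\supp\mu_{n_i}$, and put $u_i=\beta_{N_{i+1},\delta/4}(1-\beta_{N_i,\delta})g_i$.

On $\supp\mu_{n_i}$ we have $u_i=(1-\beta_{N_i,\delta})g_i$ and $u_l=0$ for $l>i$. Thus $G=\sum_iu_i$ belongs to $S_\delta\B$ and satisfies $|\pair{\mu_{n_i},G}|>\eps/2$ for all $i$. This contradicts the nullity of $(\mu_n)$.
\end{proof}

\begin{lemma}[No Concentration]\label{lem:conc}
If $(\mu_n)$ is null, $\B\in\BB$, and $(g_n)$ is a concentrating sequence in $\B$, then $\pair{\mu_n,g_n}\to0$.
\end{lemma}

\begin{proof}
Otherwise we may assume that $|\pair{\mu_n,g_n}|>\eps>0$ for all $n$. We first find the point at which $(g_n)$ concentrates. By Lemma \ref{lem:escape}, for each $\delta$ there is $N_\delta$ such that $\beta_{N_\delta,\delta}\,g_n\not\equiv0$ for large $n$. After passing to a diagonal subsequence, there are points $z_\delta\in F_{N_\delta}$ such that $\{g_n\ne0\}$ meets $B_{2\delta}(z_\delta)$ for large $n$.

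If $\delta'\le\delta$, the definition of concentration, applied to $[\{z_\delta,z_{\delta'}\}]_{2\delta}$, gives $d(z_\delta,z_{\delta'})\le8\delta$. So $z_\delta$ converges as $\delta\to0$ to a point $p$ with $d(z_\delta,p)\le8\delta$. Using concentration once more, for each $N\ge N_\delta$ we get
\begin{equation}\label{eq:near}
\{g_n\ne0\}\cap[F_N]_{2\delta}\subset B_{15\delta}(p)\qquad\text{for large }n .
\end{equation}

Fix $k$ and take $\delta=r_{k+1}$. By \eqref{eq:psi} and \eqref{eq:near}, for each $N\ge N_\delta$ we have $\beta_{N,\delta}(1-\psi^p_k)g_n\equiv0$ for large $n$. Lemma \ref{lem:escape}, applied to the null sequence $((1-\psi^p_k)\mu_n)_n$, now shows that $\pair{\mu_n,(1-\psi_k^p)g_n}\to0$. Also $\pair{\mu_n,\psi^p_k}\to0$, and $(g_n(p))$ is bounded. Hence
\begin{equation}\label{eq:hump}
\liminf_{n\to\infty}\big|\pair{\mu_n,\psi^p_k\,(g_n-g_n(p))}\big|\ge\eps\qquad\text{for every }k .
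\end{equation}

Put $k_1=1$. Given $k_i$ and $u_1,\dots,u_{i-1}$ in the linear span of $\bigcup\BB$, use \eqref{eq:hump} to choose $n_i>n_{i-1}$ with
$$\big|\pair{\mu_{n_i},\psi^p_{k_i}(g_{n_i}-g_{n_i}(p))}\big|>\eps/2,\qquad|\pair{\mu_{n_i},u_1+\dots+u_{i-1}}|<\eps/4 .$$
Choose $k_{i+1}>k_i$ such that $\supp\mu_{n_i}\cap B_{11r_{k_{i+1}}}(p)\subset\{p\}$, and put
$$u_i=(\psi^p_{k_i}-\psi^p_{k_{i+1}})(g_{n_i}-g_{n_i}(p)).$$
On $\supp\mu_{n_i}$ we have $u_i=\psi^p_{k_i}(g_{n_i}-g_{n_i}(p))$ and $u_l=0$ for $l>i$. So $G=\sum_iu_i$ belongs to $A\B$ and $|\pair{\mu_{n_i},G}|>\eps/4$ for all $i$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:factor}}
Call a set $\B$ \textit{controlled} if $|\mu_n|_\B\to0$ for every null sequence $(\mu_n)$. Subsets, finite unions, finite sums and bounded scalar multiples of controlled sets are controlled. So is $\chi\B$, if $\B$ is controlled and $\chi\in\mathcal{R}$. Lemma \ref{lem:escape} yields the following criterion:
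\begin{equation}\label{eq:crit}
\text{if $\B\in\BB$ and, for some $\delta$, all the sets $\beta_{N,\delta}\B$ are controlled, then so is $\B$.}
\end{equation}

\begin{proposition}\label{prop:control}
Every member of $\BB$ is controlled.
\end{proposition}

\begin{proof}
The set $\{1\}$ is controlled. For $\B_0$, let $(\mu_n)$ be null and $g_n\in\B_0$. Every subsequence of $(g_n)$ has a further subsequence that is constant, escaping or concentrating. Along it, $\pair{\mu_n,g_n}\to0$ by nullity, Lemma \ref{lem:escape} or Lemma \ref{lem:conc}, respectively. So $\B_0$ is controlled.

It remains to show that, if $\B\in\BB$ is controlled, then so are the sets (a)--(d). Case (a) was noted above.

(b) If $j>N$, then $\beta_{N,r_k/2}\,\psi_{j,k}\equiv0$. Thus $\beta_{N,r_k/2}P_k\B$ is contained in a finite union of sets $\chi\B$ with $\chi\in\mathcal{R}$, and \eqref{eq:crit} applies.

(c) Wherever $\beta_{N,\delta/8}\neq0$, we have $\beta_{m,\delta/4}=\beta_{m,\delta}=1$ for all $m\ge N$. After multiplying an element of $S_\delta\B$ by $\beta_{N,\delta/8}$, we may therefore replace each $N_i$ by $N_i\wedge N$, and the terms with $N_i\ge N$ disappear. What remains is a sum of at most $N$ terms $\chi g$, with $g\in\B$ and $\chi$ in a finite subset of $\mathcal{R}$ that depends only on $N$ and $\delta$. Again \eqref{eq:crit} applies.

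(d) Let $(\mu_n)$ be null and $G_n\in A\B$. For $m\ge1$ write $G_n=H_{n,m}+T_{n,m}$, where $H_{n,m}$ collects the terms with $k<m$. For fixed $m$, the functions $H_{n,m}$ lie in a finite sum of bounded scalar multiples of the sets $P_k\B$ and $P_k\{1\}$ with $k\le m$. These are controlled by case (b), so $\pair{\mu_n,H_{n,m}}\to0$ as $n\to\infty$. Choose $m_n\to\infty$ so slowly that $\pair{\mu_n,H_{n,m_n}}\to0$. The function $T_{n,m_n}$ belongs to $A\B$ and vanishes outside a ball of radius $11r_{m_n}$. These functions form a concentrating sequence, so $\pair{\mu_n,T_{n,m_n}}\to0$ by Lemma \ref{lem:conc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:factor}]
We may assume that $q\neq0$. Enumerate $\BB$ as $\B_0,\B_1,\dots$. Put $c_{(0)}=1$ and choose $c_{(j)}>0$ with
$$\sum_{j\ge1}c_{(j)}\sup_{g\in\B_j}\Lip(g)\le\Lip(q).$$
Define
$$K:M\to\Big(\sum_{j\ge0}\ell_\infty(\B_j)\Big)_{\ell_1},\qquad K(x)=\Big(c_{(j)}\big(g(x)-g(0)\big)_{g\in\B_j}\Big)_{j\ge0},$$
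and let $Z$ be the closed linear span of $K(M)$. Then $Z$ is separable and $\Lip(K)\le2\Lip(q)$. Reading off the entries of the $0$th component that correspond to the coordinates of $q$ defines an operator $Q:Z\to\ell_\infty$ with $\|Q\|\le1$ and $QK=q$. It takes values in $c_0$ because $q$ does.

Let $(z_n)$ be weakly null in $Z$. After a norm null perturbation, $z_n=\sum_x\mu_n(\{x\})K(x)$ with $\mu_n$ finitely supported and of total mass $0$. The entries of $z_n$ are the numbers $c_{(j)}\pair{\mu_n,g}$ with $g\in\B_j$, so $(\mu_n)$ is null. The $j$th component of $z_n$ has norm $c_{(j)}|\mu_n|_{\B_j}$, which tends to $0$ by Proposition \ref{prop:control}. By Section \ref{pre:schur}, $\|z_n\|\to0$.
\end{proof}

\section{Proof of Theorems \ref{ThmA} and \ref{ThmB}}\label{sec:A}

Theorem \ref{ThmA} will follow from Theorem \ref{thm:factor} and the next statement.

\begin{theorem}\label{thm:shift}
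There is a bi-Lipschitz bijection $h:c_0\oplus_\infty c_0\to c_0$ with $h(0)=0$ such that the coordinates of the map $q(u,v)=h(u,v)-u$ form a thin set on every closed ball.
\end{theorem}

The map $h$ is a shift along directions that depend on the point. We begin with the linear shifts.

\subsection{Shifts along frames}
Let $\Gamma$ be the countable set of pairs $(l,z)$, where $l\ge0$ is an integer and $z=(z_j)_{1\le j<l}$ is a tuple of integers (empty if $l\le1$). Put
$$H=c_0(\Gamma),\qquad U=c_0(\NN^2;H),\qquad X=U\oplus_\infty c_0 .$$
Both $U$ and $X$ are isometric to $c_0$. We write $x=(u,v)\in X$ and call the indices $b=(i,k)\in\NN^2$ \textit{blocks}. The \textit{size} of $x$ at the block $(i,k)$ is
$$s_{i,k}(x)=\|u_{i,k}\|\vee\|u_{i,k-1}\|,\qquad\text{where }\|u_{i,0}\|\text{ stands for }|v_i| .$$
Each $s_b$ is 1-Lipschitz, and $s_b(x)\to0$ as $b$ leaves finite sets.

A \textit{frame} is a pair $\omega=(w,w^*)\in H\times H^*$ with $\|w\|=\|w^*\|=w^*(w)=1$. The distance between two frames is $|\omega-\omega'|=\|w-w'\|\vee\|w^*-w'^*\|$. Given a family of frames $\Omega=(w_b,w^*_b)_b$, define $L_\Omega:X\to U$ by
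\begin{equation}\label{eq:L}
(L_\Omega x)_{i,k}=u_{i,k}+(a_{i,k-1}-a_{i,k})\,w_{i,k},\qquad a_{i,0}=v_i,\quad a_{i,k}=w^*_{i,k}(u_{i,k}).
\end{equation}

\begin{lemma}[Linear Shifts]\label{lem:linear}
The operator $L_\Omega$ is a surjective isomorphism with $\|L_\Omega\|\le3$ and $\|L_\Omega^{-1}\|\le3$. For two families $\Omega=(\omega_b)$ and $\Omega'=(\omega'_b)$,
\begin{equation}\label{eq:pert}
\|L_\Omega x-L_{\Omega'}x\|\le4\sup_b\,s_b(x)\,|\omega_b-\omega'_b|\qquad(x\in X).
\end{equation}
\end{lemma}

\begin{proof}
Given $y\in U$, the unique solution of $L_\Omega(u,v)=y$ is obtained from
$$a_{i,k-1}=w^*_{i,k}(y_{i,k}),\qquad v_i=a_{i,0},\qquad u_{i,k}=y_{i,k}+(a_{i,k}-a_{i,k-1})w_{i,k}.$$
This proves the first assertion. Let $m$ be the supremum in \eqref{eq:pert}. Then $|a_{i,k}-a'_{i,k}|\le m$ for all $k\ge0$, and $|a_{i,k-1}-a_{i,k}|\,\|w_{i,k}-w'_{i,k}\|\le2m$. These two estimates give \eqref{eq:pert}.
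\end{proof}

Next we choose a frame for each point $x$ and each size $s>0$. As $s$ decreases, the frame records more and more precisely where $x$ is. Let $\xi_1,\xi_2,\dots$ list all the coordinate functionals of $X$, and put
$$\eta=\tfrac1{500},\qquad t(s)=0\vee\eta\log(\eta/s).$$
Define $\omega(x,s)=(w(x,s),w^*(x,s))\in c_0(\Gamma)\times\ell_1(\Gamma)$ by
\begin{align*}
w_{l,z}(x,s)&=\theta(t(s)-l)\,\min_{1\le j<l}\theta(l\xi_j(x)-z_j),\\
w^*_{l,z}(x,s)&=\varphi(t(s)-l)\prod_{1\le j<l}\varphi(l\xi_j(x)-z_j),
\end{align*}
where empty minima and products equal $1$.

\begin{lemma}[Slowly Moving Frames]\label{lem:frames}
Each $\omega(x,s)$ is a frame, and
$$(s\wedge s')\,|\omega(x,s)-\omega(x',s')|\le\tfrac1{50}\big(\|x-x'\|\vee|s-s'|\big).$$
\end{lemma}

\begin{proof}
The vector $w^*(x,s)$ is a probability vector. The vector $w(x,s)$ is finitely supported, has entries in $[0,1]$, and equals $1$ on the support of $w^*(x,s)$. So they form a frame.

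Assume that $s\le s'$. The map $t\mapsto(\varphi(t-n))_{n\in\ZZ}$ is 2-Lipschitz into $\ell_1(\ZZ)$. Hence the factors of level $l$ that involve $x$ are $2l^2$-Lipschitz in $x$, as maps into $c_0$ and $\ell_1$ respectively. They are constant for $l\le1$. A level $l\ge2$ contributes to $\omega(\cdot,s)$ only if $t(s)>l-2$, that is, $s<\eta e^{-(l-2)/\eta}$, and then $2l^2s\le8\eta$. Therefore
$$s\,|\omega(x,s)-\omega(x',s)|\le8\eta\|x-x'\| .$$
Moreover,
$$s\,|\omega(x',s)-\omega(x',s')|\le2s\,|t(s)-t(s')|\le2\eta|s-s'| .$$
Adding these inequalities completes the proof.
\end{proof}

\subsection{The nonlinear shift}

\begin{proof}[Proof of Theorem \ref{thm:shift}]
For $\tau\ge0$ and $x\in X$, let $\Omega_\tau(x)$ be the family of frames $\omega(x,s_b(x)+\tau)$. If $s_b(x)+\tau=0$, any fixed frame may be used, as the choice has no effect. Define
$$h_\tau(x)=L_{\Omega_\tau(x)}\,x,\qquad h=h_0 .$$

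\smallskip
\textit{The maps $h_\tau$ are bi-Lipschitz.} Let $x,x'\in X$. Form a family $\Omega$ by taking, at each block $b$, the frame from $\Omega_\tau(x)$ if $s_b(x)\ge s_b(x')$ and the frame from $\Omega_\tau(x')$ otherwise. The family $\Omega$ can differ from $\Omega_\tau(x)$ only at blocks where $x$ has the smaller size, and likewise for $x'$. By \eqref{eq:pert} and Lemma \ref{lem:frames}, both $\|h_\tau(x)-L_\Omega x\|$ and $\|h_\tau(x')-L_\Omega x'\|$ are at most $\frac4{50}\|x-x'\|$. Thus
\begin{equation}\label{eq:approx}
\|h_\tau(x)-h_\tau(x')-L_\Omega(x-x')\|\le\tfrac8{50}\|x-x'\| .
\end{equation}
With Lemma \ref{lem:linear}, this gives
$$\tfrac16\|x-x'\|\le\|h_\tau(x)-h_\tau(x')\|\le4\|x-x'\| .$$
In particular, each $h_\tau$ has closed range.

\smallskip
\textit{The map $h$ is onto.} Let $\tau>0$ and $x_0\in X$. If $x,x'\in B_\tau(x_0)$, Lemma \ref{lem:frames} shows that each frame of the above family $\Omega$ is within $\frac1{50}$ of the corresponding frame of $\Omega_\tau(x_0)$. So $\|L_\Omega-L_{\Omega_\tau(x_0)}\|\le\frac4{50}$ by \eqref{eq:pert}. By \eqref{eq:approx}, the map $h_\tau-L_{\Omega_\tau(x_0)}$ is $\frac{12}{50}$-Lipschitz on $B_\tau(x_0)$.

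Since $\frac{12}{50}<\frac13$, the contraction principle shows that the range of $h_\tau$ contains a neighborhood of $h_\tau(x_0)$. This range is then open and closed, so $h_\tau$ is onto. By \eqref{eq:pert} and Lemma \ref{lem:frames}, $\|h_\tau(x)-h(x)\|\le\frac4{50}\tau$ for every $x$. Hence the closed range of $h$ is dense, and $h$ is onto.

\smallskip
\textit{The coordinates of $q$ are thin.} Fix a closed ball $M\subset X$. Since $q$ is Lipschitz, its coordinates form a bounded set on $M$. They are indexed by triples $(b,l,z)$. By \eqref{eq:L}, if $q_{b,l,z}(x)\neq0$, then $s_b(x)>0$ and $w_{l,z}(x,s_b(x))\ne0$. Consequently
\begin{equation}\label{eq:support}
s_b(x)>\sigma_l:=\eta e^{-(l+2)/\eta}\qquad\text{and}\qquad|l\xi_j(x)-z_j|<2\quad(1\le j<l).
\end{equation}
Consider a sequence $g_n=q_{b_n,l_n,z_n}$ of these functions on $M$. We may assume that none is identically zero and that $(l_n)$ is constant or tends to infinity.

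Suppose that $l_n\to\infty$. Let $F\subset M$ be finite, let $\delta>0$, and take $x,x'\in\{g_n\ne0\}\cap[F]_\delta$. For $j<l_n$ we have $|\xi_j(x-x')|<4/l_n$ by \eqref{eq:support}. For $j\ge l_n$ we have
$$|\xi_j(x-x')|\le2\delta+2\max_{y\in F}\ \sup_{j'\ge l_n}|\xi_{j'}(y)| ,$$
and the last term tends to $0$. So $(g_n)$ is concentrating.

Suppose that $l_n=l$ for all $n$. As $M$ is bounded, \eqref{eq:support} leaves finitely many possibilities for $z_n$. So there is a subsequence that is constant, or one along which the blocks $b_n$ are distinct. In the second case, for every finite $F$ we eventually have $s_{b_n}<\sigma_l$ on $[F]_{\sigma_l/2}$. By \eqref{eq:support}, this subsequence is escaping.
\end{proof}

\subsection{Absorbing $c_0$}

\begin{proof}[Proof of Theorem \ref{ThmA}]
Let $h,q:c_0\oplus_\infty c_0\to c_0$ be given by Theorem \ref{thm:shift}. For $n\ge0$, apply Theorem \ref{thm:factor} to the restriction of $q$ to $B_{2^{n+1}}(0)$, obtaining $Z_n$, $K_n$ and $Q_n$.

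Let $(\chi_n)_{n\ge0}$ be the partition of unity on $[0,\infty)$ whose members are constant on $[0,1]$, affine between consecutive powers of $2$, and satisfy $\chi_n(2^n)=1$. Define
$$Z=\Big(\sum_{n\ge0}Z_n\Big)_{\ell_1},\qquad K(x)=\big(\chi_n(\|x\|)K_n(x)\big)_{n\ge0},\qquad Q((z_n)_n)=\sum_{n\ge0}Q_nz_n,$$
where the $n$th component of $K(x)$ is $0$ if $\|x\|\ge2^{n+1}$. Then $Z$ is a separable Schur space, $\|Q\|\le1$ and $QK=q$. The components of $K$ are uniformly Lipschitz, because $\Lip(\chi_n)\le2^{1-n}$ and $\|K_n\|\le2^{n+2}\Lip(q)$ on $B_{2^{n+1}}(0)$. At most two of them are nonzero at any point. Hence $K$ is Lipschitz.

Let $Y\supset Z$ be separable. Extend $Q$ to an operator $Y\to c_0$ by Sobczyk's theorem, and define the Lipschitz map
$$\Phi:Y\oplus c_0\to Y,\qquad\Phi(y,v)=y+K(Qy,v).$$
It satisfies $Q\Phi(y,v)=Qy+q(Qy,v)=h(Qy,v)$. So the equation $\Phi(y,v)=y'$ forces
\begin{equation}\label{eq:inverse}
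(u,v)=h^{-1}(Qy'),\qquad y=y'-K(u,v),
\end{equation}
where $u=Qy$. Conversely, given $y'\in Y$, define $u$, $v$ and $y$ by \eqref{eq:inverse}. Then $Qy=h(u,v)-q(u,v)=u$, and so $\Phi(y,v)=y'$. Thus $\Phi$ is a bijection, and its inverse is Lipschitz by \eqref{eq:inverse}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB}]
By the theorem of Bourgain and Pisier, $Z$ lies in a separable $\mathcal{L}_\infty$-space $Y$ with the Schur property. By Theorem \ref{ThmA}, $c_0$ bi-Lipschitz embeds into $Y$. Aharoni's theorem finishes the proof.
\end{proof}

\section{The structure of subsets of RNP spaces}\label{sec:rnp}

We turn to Theorem \ref{ThmC}. The implication (iii)$\Rightarrow$(i) holds because $\RR^n\oplus\Free(P)$ has the RNP by \cite[Theorem C]{AGPP}. For (i)$\Rightarrow$(ii), extend the embeddings to the closures of the pieces, use inner regularity of $\mu$, and note that every subset of an RNP space has tangents. By exhaustion, (ii)$\Rightarrow$(iii) reduces to the following statement.

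\begin{theorem}\label{thm:split}
Let $K$ be a compact subset of a separable Banach space $X$, and assume that $K$ has tangents and finite Hausdorff dimension. Let $\mu\ne0$ be a finite Borel measure on $K$. Then some compact subset of positive measure bi-Lipschitz embeds into $\RR^n\times P$, where $n\le\dim_HK$ and $P$ is compact and purely 1-unrectifiable.
\end{theorem}

We keep these hypotheses for the rest of the section. We first find the Euclidean factor and then the unrectifiable one.

\subsection{The Euclidean factor}
The next lemma is a version of the decomposability bundle of \cite{AM}. Its proof uses the fragment-wise gradients of Bate, Eriksson-Bique and Soultanis \cite{BES}; see also \cite{CES}.

\begin{lemma}[Tangent Field]\label{lem:tangent}
There are $n\le\dim_HK$, a compact set $K_1\subset K$ of positive measure, a bounded linear map $\phi:X\to\RR^n$ and a continuous map $T$ from $K_1$ into the operators $\RR^n\to X$, such that $\gamma'=T(\gamma)\,\phi\gamma'$ almost everywhere for every fragment $\gamma$ in $K_1$.
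\end{lemma}

\begin{proof}
Let $\mathcal{D}\subset X^*$ be the rational span of a sequence that separates the points of $X$. Call a Borel function $\rho\ge0$ on $K$ \textit{admissible} for $x^*\in\mathcal{D}$ if there is a $\mu$-null Borel set $S$ such that every fragment $\gamma$ in $K$ satisfies
$$|x^*(\gamma')|\le\rho(\gamma)\|\gamma'\|\qquad\text{almost everywhere on }\gamma^{-1}(K\setminus S).$$
The constant $\|x^*\|$ is admissible, and so are countable infima of admissible functions. Hence there is an admissible function $x\mapsto N_x(x^*)$ that is minimal $\mu$-almost everywhere. Put
$$V(x)=\{v\in X:\text{ for some }C<\infty,\ |x^*(v)|\le CN_x(x^*)\text{ for all }x^*\in\mathcal{D}\}.$$
This is a field of linear subspaces with Borel graph. Since $\mathcal{D}$ is countable, after removing one null set from $K$ we have $\gamma'\in V(\gamma)$ almost everywhere for every fragment $\gamma$.

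We claim that $\dim V(x)\le\dim_HK$ for almost every $x$. If $\dim V(x)\ge m$, then some $\Psi\in\mathcal{D}^m$ maps $V(x)$ onto $\RR^m$. So there is $c>0$ with $N_x(a\cdot\Psi)\ge c|a|$ for all $a\in\mathbb{Q}^m$. If the claim fails, then by countability a single choice of $m>\dim_HK$, $\Psi$ and $c$ works on a compact set $E$ of positive measure.

The set $\Psi(E)$ is Lebesgue null. Apply Theorem \ref{thm:cone} to the image of $\mu|_E$ under $\Psi$, with $\eps<\frac12\wedge\frac{c}{4\|\Psi\|}$, and choose $a'\in\mathbb{Q}^m$ with $|a-a'|\le\eps$. By minimality,
$$N_x(a'\cdot\Psi)\le2\eps\|\Psi\|<c|a'|$$
almost everywhere on $E\cap\Psi^{-1}(F)$, a set of positive measure. This contradiction proves the claim.

By the measurable selection theorem and Lusin's theorem, there is a compact set of positive measure, disjoint from the removed null set, on which $V(x)$ has constant dimension $n$ and a continuous basis. Take a point $x_0$ in the support of the restriction of $\mu$ to this set, and a bounded linear $\phi:X\to\RR^n$ that is bijective on $V(x_0)$. On a small closed relative neighborhood $K_1$ of $x_0$, the map $T(x)=(\phi|_{V(x)})^{-1}$ is defined and continuous, and it has the required property.
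\end{proof}

The following elementary device is used twice.

\begin{lemma}[Staircases]\label{lem:stair}
Let $E\subset K$ be compact, $g:E\to\RR$ continuous, $0<\eta<\frac12$ and $\tau>0$. There are a nondecreasing $(1/\eta)$-Lipschitz function $\sigma:\RR\to\RR$ with $|\sigma(t)-t|\le\tau$, and a compact set $E'\subset E$ with $\mu(E\setminus E')\le2\eta\mu(E)$, such that $\sigma$ is constant near each point of $g(E')$.
\end{lemma}

\begin{proof}
For $t_0\in[0,\tau]$ and each $k\in\ZZ$, let $\sigma$ rise linearly from $t_0+k\tau$ to $t_0+(k+1)\tau$ on $[t_0+k\tau,\,t_0+(k+\eta)\tau]$, and let it be constant between these intervals. Remove from $E$ the preimages under $g$ of the concentric open intervals of length $2\eta\tau$. The removed measure has average $2\eta\mu(E)$ over $t_0$, so some $t_0$ works.
\end{proof}

We now correct the identity map so that it has derivative zero along all fragments. The iteration is that of Alberti's Lusin-type theorem for gradients \cite{Alberti}.

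\begin{lemma}[Removing the Tangent Field]\label{lem:remove}
There are a compact set $K_2\subset K_1$ of positive measure and $C<\infty$ such that
$$\|x-y\|\le C\big(|\phi(x-y)|+d_{ur}(x,y)\big)\qquad(x,y\in K_2),$$
where $d_{ur}$ is computed in $K_2$.
\end{lemma}

\begin{proof}
If $n=0$, apply \eqref{eq:gaps} to the identity map of $K_1$. Let $n\ge1$, and give $\RR^n$ the maximum norm. Put
$$\eta_j=2^{-j}/(4n),\qquad \eps_j=2^{-j-2}\eta_j/(1+\|\phi\|).$$
Restrict to a set of positive measure on which $T$ is within $\eps_1/2$ of a constant $T_0$. Approximate $T$ uniformly by simple functions and apply Lusin's theorem. This gives a compact set $E$ of positive measure on which $T=T_0+\sum_{j\ge1}T_j$, where each $T_j$ is locally constant and $\|T_j\|\le\eps_j$. In particular each $T_j$ is Lipschitz on $E$.

Apply Lemma \ref{lem:stair} to each coordinate $\phi_i$ of $\phi$, with parameters $\eta_j$ and $\tau_j\le1$, obtaining functions $\sigma_{j,i}$. Put
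$$f_j(x)=T_j(x)\big(\phi_i(x)-\sigma_{j,i}(\phi_i(x))\big)_{i\le n}.$$
If $\tau_j$ is small enough, then
$$\Lip(f_j)\le\eps_j\|\phi\|/\eta_j+\tau_j\Lip(T_j)\le2^{-j-1}.$$
The intersection $K_2$ of all the sets $E'$ has measure at least $\mu(E)/2$. For $x\in K_2$ and $y\in K_2$ close enough to $x$, we have $f_j(y)-f_j(x)=T_j(x)\phi(y-x)$.

Consider $f(x)=x-T_0\phi x-\sum_{j\ge1}f_j(x)$. For every fragment $\gamma$ in $K_2$,
$$(f\circ\gamma)'=\gamma'-T(\gamma)\phi\gamma'=0\quad\text{almost everywhere.}$$
So $\|f(x)-f(y)\|\le\Lip(f)\,d_{ur}(x,y)$ by \eqref{eq:gaps}. Finally,
$$\|x-y\|\le\|f(x)-f(y)\|+\|T_0\|\,|\phi(x-y)|+\tfrac12\|x-y\| ,$$
and the lemma follows.
\end{proof}

\subsection{The purely 1-unrectifiable factor}
The quotient of $K_2$ by $d_{ur}$ need not be purely 1-unrectifiable \cite[Section 5]{AGPP}. The next lemma repairs this at the cost of some measure. It begins with the weighted path distances used in \cite{Bate} and \cite[Section 2]{AGPP}.

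\begin{lemma}[Unrectifiable Quotient]\label{lem:quotient}
There are a compact set $K_3\subset K_2$ of positive measure and a 2-Lipschitz map $\Theta:K_2\to\ell_\infty$ such that $\|\Theta x-\Theta y\|\ge d_{ur}(x,y)$ for all $x,y\in K_2$ and $\Theta(K_3)$ is purely 1-unrectifiable.
\end{lemma}

\begin{proof}
Let $W$ be the closed convex hull of $K_2$, which is compact. For $p,x\in K_2$, $0<\eta<1$ and $\delta>0$, let $g_{p,\eta,\delta}(x)$ be the infimum of $\int_\gamma\rho\,ds$ over Lipschitz curves $\gamma$ in $W$ from $p$ to $x$, where $\rho=\eta$ on $[K_2]_\delta$ and $\rho=1$ elsewhere. This function is 1-Lipschitz, vanishes at $p$, and is $\eta$-Lipschitz on pairs of points at distance at most $\delta$. We claim that
\begin{equation}\label{eq:lsc}
\liminf_{\delta\to0}g_{p,\eta,\delta}(x)\ge d_{ur}(p,x).
\end{equation}

Indeed, take $\delta_k\to0$ realizing the lower limit, and curves $\gamma_k$ that are optimal to within $1/k$. Their lengths are at most $L=(1+\diam W)/\eta$. Parametrize them by arclength and extend them by the constant $x$ to $[0,L]$. A subsequence converges uniformly to a 1-Lipschitz curve $\gamma$. If $\gamma(t)\notin K_2$, then $\gamma_k(t)\notin[K_2]_{\delta_k}$ for large $k$. By Fatou's lemma, $\lambda([0,L]\setminus\gamma^{-1}(K_2))$ is at most the left side of \eqref{eq:lsc}. Restricting $\gamma$ to $\gamma^{-1}(K_2)$ proves the claim.

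Let $(p_j,p'_j)$ be a sequence that accumulates at every point of $K_2\times K_2$, and put $\eta_j=2^{-j-2}$. By \eqref{eq:lsc}, choose $\delta_j$ so that $g_j=g_{p_j,\eta_j,\delta_j}$ satisfies
$$g_j(p'_j)\ge d_{ur}(p_j,p'_j)-1/j .$$
Apply Lemma \ref{lem:stair} to $g_j$, with parameters $\eta_j$ and $\tau_j=(\delta_j/2)\wedge(1/j)$, obtaining $\sigma_j$ and $E'_j$. Put $\Theta=(\sigma_j\circ g_j)_j$ and $K_3=\bigcap_jE'_j$. Then $\mu(K_3)\ge\mu(K_2)/2$.

Each $\sigma_j\circ g_j$ is 2-Lipschitz. For pairs at distance at most $\delta_j$, the constants $\eta_j$ and $1/\eta_j$ cancel. For the other pairs, $\sigma_j$ adds at most $2\tau_j\le\delta_j$ to the increment of $g_j$. Letting $(p_j,p'_j)\to(x,y)$ along a subsequence gives $\|\Theta x-\Theta y\|\ge d_{ur}(x,y)$.

Each coordinate of $\Theta$ is locally constant on $K_3$, so it takes finitely many values there. If $\gamma:A\to\Theta(K_3)$ is a fragment, every coordinate of $\gamma$ therefore has derivative $0$ almost everywhere. Applying \eqref{eq:gaps} to each coordinate yields
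$$\|\gamma(t)-\gamma(s)\|\le\Lip(\gamma)\,\lambda([s,t]\setminus A).$$
At a density point of $A$, this is incompatible with $\gamma$ being bi-Lipschitz. Thus $\Theta(K_3)$ is purely 1-unrectifiable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:split}]
By Lemmas \ref{lem:remove} and \ref{lem:quotient}, the map $x\mapsto(\phi x,\Theta x)$ is a bi-Lipschitz embedding of $K_3$ into $\RR^n\times\Theta(K_3)$.
\end{proof}

\end{document}
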